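\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\vfi}{\varphi}
\newcommand{\SL}{\mathrm{SL}(2,\RR)}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator*{\Av}{Av}

\title[Large deviation principle for the Teichm\"uller flow]
{The Large Deviation Principle for the Teichm\"uller Flow on the Moduli Space of Abelian Differentials}
\author{Claude}
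\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D40, 37A50, 32G15, 60F10}
\keywords{Teichm\"uller flow, large deviations, entropy, escape of mass}

\begin{document}

\begin{abstract}
The full large deviation principle is established for the empirical measures of the Teichm\"uller flow, with respect to the Masur--Veech measure and to every other ergodic $\SL$-invariant probability. The rate is the entropy deficit plus the mass lost at infinity. This strengthens the bound of Ara\'ujo and Bufetov~\cite{AB}. Corollaries include the value of the entropy at infinity and exact rates for Birkhoff integrals. For a bounded nondegenerate H\"older observable the rate exists for small deviations, but it may fail to exist for larger ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Teichm\"uller flow.}

Let $\mathcal M_\kappa$ be the moduli space of abelian differentials of area one and genus $g\ge2$ with zeros of orders $\kappa=(k_1,\dots,k_\sigma)$. The group $\SL$ acts on it. The Teichm\"uller flow and the horocycle flow are given by
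\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

Throughout, $\mu$ is an ergodic $\SL$-invariant probability measure on $\mathcal M_\kappa$, and $\HH$ is its support. Eskin and Mirzakhani \cite{EMi} proved that $\mu$ is \emph{affine}. This means that the cone over $\HH$ is properly immersed and is cut out in period coordinates by real linear equations, and that $\mu$ is induced by Lebesgue measure in these coordinates. We write $h$ for the complex dimension of the cone. The basic example is the Masur--Veech measure on a connected component of $\mathcal M_\kappa$, for which $h=2g-1+\sigma$.

For $\vfi:\HH\to\RR$ put $S_T\vfi(x)=\int_0^T\vfi(g_tx)\,dt$ and $\|\vfi\|=\sup|\vfi|$.

Athreya \cite{Ath} obtained exponential bounds for the time spent outside a large compact set. For the Masur--Veech measure, Ara\'ujo and Bufetov \cite{AB} proved that
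\begin{equation}\label{eq:AB}
\limsup_{T\to\infty}\frac1T\log\mu\{|S_T\vfi|\ge\epsilon T\}<0\qquad(\epsilon>0)
\end{equation}
if $\vfi$ is bounded and H\"older in the sense of Veech, has mean zero, and has nonzero integral over some periodic orbit. Their upper and lower rates for the underlying symbolic flow do not match, and they suggest that sharper results should hold. On a general $\HH$, Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik \cite{A+} used exponential covering estimates to bound the dimension of the set of directions in which a bounded continuous observable deviates from its mean. For homogeneous spaces, Kim and Mor \cite{KM} have sub-Gaussian upper bounds.

Exact rates are known in symbolic dynamics. Takahasi \cite{Ta} proved large deviation principles for countable Markov shifts, and Iommi, Jordan and Velozo \cite{IJV} recently did so for suspension flows over them. The main theorem of \cite{IJV} concerns a single observable that induces a function of summable variations, and orbit segments whose two ends lie over a fixed finite set of symbols. It also gives a rate for the segments that escape to infinity in the symbolic model.

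In this paper we find the exact rate on the moduli space itself, for the whole empirical measure and with no restriction on the orbits.

\subsection{Empirical measures.}

Let $\cP$ be the set of Borel measures of mass at most one on $\HH$, with the topology of convergence on compactly supported continuous functions. Placing the missing mass at infinity identifies $\cP$ with the probabilities on the one-point compactification, so $\cP$ is compact and metrizable.

Let $\cI\subset\cP$ be the set of $g_t$-invariant probabilities, and let $h_\nu$ be the entropy of $g_1$ with respect to $\nu\in\cI$. Define
\[
\cE_T(x)=\frac1T\int_0^T\delta_{g_tx}\,dt,\qquad
I(m\nu)=m(h-h_\nu)+(1-m)
\]
for $\nu\in\cI$ and $0\le m\le1$. At measures that are not invariant, set $I=+\infty$. Our main result is the following.

\begin{maintheorem}\label{thm:A}
For every closed $\cF\subset\cP$ and every open $\cU\subset\cP$,
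\begin{align*}
\limsup_{T\to\infty}\frac1T\log\mu\{x:\cE_T(x)\in\cF\}&\le-\inf_{\cF}I,\\
\liminf_{T\to\infty}\frac1T\log\mu\{x:\cE_T(x)\in\cU\}&\ge-\inf_{\cU}I.
\end{align*}
The function $I$ is lower semicontinuous, and $\mu$ is its only zero.
\end{maintheorem}

Thus losing a proportion $1-m$ of the mass costs exactly $1-m$, whatever the genus and whatever $\mu$. The last assertion says in particular that $\mu$ is the unique measure of maximal entropy on $\HH$. For the Masur--Veech measure this is a theorem of Bufetov and Gurevich \cite{BG}, which we do not use.

\begin{maintheorem}\label{thm:B}
Let $\nu\in\cI$ and $0\le m\le1$. If $\nu_k\in\cI$ converge to $m\nu$, then
\[
\limsup_{k\to\infty}h_{\nu_k}\le m\,h_\nu+(1-m)(h-1).
\]
Equality holds for some sequence of compactly supported $\nu_k\in\cI$ converging to $m\nu$. In particular, the entropy at infinity is $h-1$.
\end{maintheorem}

Inequalities of this form go back to Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} for the modular surface. Velozo \cite{Vel} treats negatively curved manifolds, and also proves large deviation upper bounds on a space of measures of mass at most one. For strata, the exponent $h-1$ is known from the counting of periodic orbits in the thin part \cite{EMR,Ha1,Ha2}.

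\subsection{Birkhoff integrals.}

For a bounded Borel function $\vfi$ with $\mu(\vfi)=0$, set
\begin{gather*}
D_T(\vfi,\epsilon)=\{S_T\vfi\ge\epsilon T\},\qquad
\epsilon_\vfi=\sup_{\nu\in\cI}\nu(\vfi),\\
J_\vfi(\epsilon)=\inf\{h-h_\nu:\nu\in\cI,\ \nu(\vfi)\ge\epsilon\}.
\end{gather*}
The function $J_\vfi$ is nondecreasing, and it is convex because entropy is affine. It vanishes for $\epsilon\le0$, is finite and continuous for $\epsilon<\epsilon_\vfi$, and is infinite for $\epsilon>\epsilon_\vfi$. Unless Veech's name is attached, H\"older and uniform continuity refer to the Avila--Gou\"ezel--Yoccoz metric, recalled in Section~\ref{sec:geom}.

\begin{maintheorem}\label{thm:C}
Let $\vfi:\HH\to\RR$ be a bounded Borel function with $\mu(\vfi)=0$, and let $\epsilon>0$.
\begin{enumerate}
\item If $\vfi$ is continuous at $\mu$-almost every point, then \eqref{eq:AB} holds.
\item Let $\vfi$ be continuous and $\epsilon\ne\epsilon_\vfi$. Suppose either that $\vfi$ has a limit at infinity, or that $\epsilon<\epsilon_\vfi$ and the left derivative of $J_\vfi$ at $\epsilon$ is at most $1/\|\vfi\|$. Then
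\[
\lim_{T\to\infty}\frac1T\log\mu\big(D_T(\vfi,\epsilon)\big)=-J_\vfi(\epsilon).
\]
\item Let $\vfi$ be uniformly continuous and $\epsilon\ne\epsilon_\vfi$. For every compact $K\subset\HH$ with nonempty interior,
\[
\lim_{T\to\infty}\frac1T\log\mu\big(D_T(\vfi,\epsilon)\cap K\cap g_{-T}K\big)=-J_\vfi(\epsilon).
\]
\end{enumerate}
\end{maintheorem}

Item (1) contains the main theorem of \cite{AB}, without the periodic orbit hypothesis. Indeed, zippered rectangles are local coordinates at almost every point, and the metric that defines H\"older continuity in the sense of Veech induces the usual topology on an open set of full measure. Item (3) is the counterpart of the first assertion of the main theorem of \cite{IJV}.

One would like the formula of item (2) to hold for all bounded H\"older observables and all $\epsilon\ne\epsilon_\vfi$. It holds for small $\epsilon$ under the periodic orbit hypothesis of \cite{AB}, but it is false in general.

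\begin{maintheorem}\label{thm:D}
\begin{enumerate}
\item Let $\vfi$ be bounded and H\"older, with $\mu(\vfi)=0$ and with nonzero integral over some periodic orbit. For all sufficiently small $\epsilon>0$,
\[
\lim_{T\to\infty}\frac1T\log\mu\{|S_T\vfi|\ge\epsilon T\}
=\sup\{h_\nu-h:\nu\in\cI,\ |\nu(\vfi)|\ge\epsilon\}.
\]
\item There is a bounded Lipschitz function $\vfi_0$, with $\nu(\vfi_0)=0$ for all $\nu\in\cI$, such that for $0<\epsilon<1/2$ the quantity
\[
\frac1T\log\mu\{|S_T\vfi_0|\ge\epsilon T\}
\]
has limit inferior $-4\epsilon$ and limit superior $-2\epsilon$.
\end{enumerate}
\end{maintheorem}

Suppose that $\psi$ satisfies the hypotheses of item (1) and $\|\psi\|\le\eta$. Then $\vfi_0+\psi$ satisfies them too. For $3\eta<\epsilon<1/2-\eta$ its limit inferior is at most $-4(\epsilon-\eta)$ and its limit superior is at least $-2(\epsilon+\eta)$, so the limit does not exist. Hence neither the periodic orbit nor the smallness of $\epsilon$ can be removed from item (1).

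Item (2) also explains the topology in Theorem~\ref{thm:A}. With bounded continuous test functions there is no large deviation principle, for any rate function, since one would force the limit in item (2) to exist for all but countably many $\epsilon$. We do not prove Theorem~\ref{thm:D} for H\"older continuity in the sense of Veech.

\subsection{Organization of the paper}

We work in period coordinates and use no symbolic coding. Section~\ref{sec:geom} recalls the facts we need and estimates the measure of Bowen balls. Theorem~\ref{thm:A} is proved in Section~\ref{sec:emp}. The upper bound combines the test function method of Donsker and Varadhan \cite{DV} with recurrence along unstable leaves, as in \cite{AG}. The lower bound follows the scheme of Young \cite{Yo}, also used in \cite{AB}, with long excursions added as one more type of orbit segment. Section~\ref{sec:birk} contains the proofs of Theorems~\ref{thm:B} and~\ref{thm:C}, and Section~\ref{sec:holder} that of Theorem~\ref{thm:D}.

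\section{Period coordinates and Bowen balls}\label{sec:geom}

\subsection{Reduction to a manifold}

Add a level three structure, separate the self-intersections, and take a connected component. This gives a connected manifold $X$ and a proper, finite-to-one, equivariant map from $X$ onto $\HH$. The affine probability on $X$ has full support and projects to $\mu$. It is ergodic (see \cite[Proposition 2.2]{AG}), hence mixing under $g_t$ by the Howe--Moore theorem.

Pushing measures forward is continuous and preserves mass and entropy. Every invariant measure on $\HH$ has an invariant lift, obtained by averaging over the fibres. It is therefore enough to prove the theorems on $X$, where we keep the notation $\mu,\cP,\cI,I$. The function $\vfi_0$ will be defined on all of $\mathcal M_\kappa$.

Let $\tilde X$ be the universal cover of $X$, and let $Y,\tilde Y$ be the cones over $X,\tilde X$. There is a real vector space $V$ of relative cohomology classes, of dimension $h$, such that the period map
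\[
\tilde Y\to V\oplus iV,\qquad y\mapsto\Re y+i\Im y,
\]
is a local diffeomorphism. We have $g_t(a+ib)=e^ta+ie^{-t}b$ and $\area(y)=\langle\Re y,\Im y\rangle$, where $\langle\cdot,\cdot\rangle$ is the intersection form.

Deck transformations act linearly on $V$. They preserve Lebesgue measure on $V\oplus iV$, and hence also Lebesgue measure $|\cdot|$ on $V$. Lebesgue measure on $Y$, restricted to a bounded interval of areas, projects to a multiple of $\mu$.

A point of $\tilde Y$ determines a point of $X$ by rescaling to area one and projecting. Functions and distances are evaluated at points of $\tilde Y$ in this way. We often use one letter for a point and for a lift of it.

\subsection{The Avila--Gou\"ezel--Yoccoz metric}

For $y\in\tilde Y$ and $v\in V\oplus iV$ set
\[
\|v\|_y=\sup_\gamma\frac{|v(\gamma)|}{|y(\gamma)|},\qquad
V(y,r)=\{a\in V:\|a\|_y<r\},
\]
where $\gamma$ runs over the saddle connections of $y$. This is a continuous and complete Finsler metric. Along a path of length $L$, the norm of any fixed vector and the length $\sys$ of the shortest saddle connection change by a factor at most $e^L$. For these facts see \cite[\S2.2.2]{AGY} and \cite[Proposition 5.5]{AG}.

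Let $d$ denote the induced path distances on $\tilde X$ and $X$. The function
\[
\ell=\max(0,-\log\sys)
\]
on $X$ is proper and $1$-Lipschitz, and $|\ell(g_tx)-\ell(x)|\le|t|$. Hence the closed $1$-neighbourhood $K^+$ of a relatively compact set $K$ is compact. We also write $K[T]=K\cap g_{-T}K$.

The definition of the norm shows that $\|a\|_y,\|b\|_y\le\|a+ib\|_y$, that $\|\Re y+i\Im y\|_y=1$, and that $g_t$ is $e^{2|t|}$-Lipschitz. It also shows that for $a,b\in V$
\begin{equation}\label{eq:mono}
\|e^ta\|_{g_ty}\text{ is nondecreasing and }\|e^{-t}b\|_{g_ty}\text{ is nonincreasing in }t.
\end{equation}
We denote by $y+v$ the endpoint of the straight segment with initial point $y$ and velocity $v$. The next lemma is a variant of \cite[Proposition 5.3]{AG}.

\begin{lemma}\label{le:chart}
Let $y\in\tilde Y$.
\begin{enumerate}
\item The affine chart $v\mapsto y+v$ is defined for $\|v\|_y<1$.
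\item For $a\in V$, both $|\langle a,\Im y\rangle|$ and $|\langle\Re y,a\rangle|$ are at most $\|a\|_y\area(y)$.
\item If $\|v\|_y\le1/2$, then the norms at $y$ and $y+v$ agree up to a factor $2$, and $d(y,y+v)\le4\|v\|_y$.
\item If $x,z\in\tilde X$ and $d(x,z)\le1/5$, then $z=x+v$ with $\|v\|_x\le2d(x,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The length $L(s)$ of the segment from $y$ to $y+sv$ satisfies $L'\le\|v\|_ye^L$. Thus $e^{L(s)}\le(1-s\|v\|_y)^{-1}$, and completeness gives (1).

The areas of $y+sa$ and $y+isa$ are affine functions of $s$, positive for $|s|\,\|a\|_y<1$. This gives (2). It follows that $\log\area$ is $2$-Lipschitz, and so is the rescaling $y\mapsto y/\sqrt{\area(y)}$. If $\|v\|_y\le1/2$, then $L(1)\le\min(\log2,2\|v\|_y)$, and (3) follows.

Along a path from $x$ of length $L\le1/4$, the displacement of the periods has $\|\cdot\|_x$-norm at most $e^L-1\le2L$. The path therefore stays in the chart at $x$, which gives (4).
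\end{proof}

For $x$ in a compact set $K$, the ball $\|v\|_x\le1/2$ maps into a fixed compact part of $Y$ with bounded multiplicity. So, for every Borel function $f\ge0$ on $X$,
\begin{equation}\label{eq:chart}
\int_{\|v\|_x\le1/2}f(x+v)\,dv\le C_K\int f\,d\mu\qquad(x\in K).
\end{equation}

Put
\[
E^u_x=\{a\in V:\langle a,\Im x\rangle=0\},\qquad
E^s_x=\{b\in V:\langle\Re x,b\rangle=0\}.
\]
We need uniform hyperbolicity on compact sets, which is due to Forni. We recall how the following form of it is obtained (compare \cite{AG}).

\begin{lemma}\label{le:hyp}
For every compact $K$ there are $C,\chi>0$ with the following property. If the orbit of $x$ spends time at least $s$ in $K$ during $[0,t]$, then for $a\in E^u_x$ and $b\in E^s_x$
\[
\|a\|_x\le Ce^{-\chi s}\|e^ta\|_{g_tx},\qquad
\|e^{-t}b\|_{g_tx}\le Ce^{-\chi s}\|b\|_x.
\]
\end{lemma}

\begin{proof}
We treat $b$, the other case being symmetric. By \eqref{eq:mono} we may assume that $x,g_tx\in K$. Consider multiplication by $e^{-t}$ on $E^s_x$, from the norm at $x$ to the norm at $g_tx$.

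Let $V_0\subset E_x^s$ be the kernel of the projection to absolute cohomology. It carries a norm invariant under deck transformations, so our map has norm $O(e^{-t})$ on $V_0$.

The quotient $E^s_x/V_0$ is the Hodge-orthogonal sum of the line spanned by $\Re x$ and a subspace symplectically orthogonal to $\Re x$ and $\Im x$. On the line, our map has norm $O(e^{-2t})$. On the subspace, the logarithmic derivative of the Hodge norm along the flow is bounded in absolute value by a continuous function smaller than $1$, by \cite[\S2]{Fo}. All continuous norms are comparable over $K$. So the map has norm $O(e^{-2\chi s})$ on the quotient, for some $\chi\in(0,1/2)$.

Now cut the orbit at a point of $K$ into two parts, each spending time at least $s/2$ in $K$. The first part sends a unit vector to a bounded vector of $V_0$ plus a vector of norm $O(e^{-\chi s})$. The second part contracts the former by $O(e^{-s/2})$ and does not expand the latter.
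\end{proof}

\subsection{Bowen balls}

Two orbits can stay close in $X$ and still follow different homotopy classes in the thin part. For this reason we define Bowen balls through the universal cover:
\begin{gather*}
d_T(x,z)=\min_{\tilde x,\tilde z}\ \max_{0\le t\le T}d(g_t\tilde x,g_t\tilde z),\\
B_T(x,\rho)=\{z\in X:d_T(x,z)<\rho\},
\end{gather*}
where $\tilde x,\tilde z$ run over the lifts of $x,z$. Each $d_T$ is a distance inducing the topology of $X$. Moreover $d_n(g_tx,g_tz)\le d_T(x,z)$ whenever $[t,t+n]\subset[0,T]$.

Let
\[
Q_T(x,\rho)=\{a+ib:\|e^Ta\|_{g_Tx}<\rho,\ \|b\|_x<\rho\}.
\]
By \eqref{eq:mono} and Lemma~\ref{le:chart}, for $\rho\le1/4$ we have
\begin{equation}\label{eq:box}
v\in Q_T(x,\rho)\quad\Longrightarrow\quad d_T(x,x+v)<8\rho.
\end{equation}
Conversely, let $z\in B_T(x,1/10)$ and apply Lemma~\ref{le:chart}(4) at times $0$ and $T$. The period map is single-valued on $\tilde X$, so suitable lifts satisfy
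\begin{equation}\label{eq:unbox}
z=x+v,\qquad\|v\|_x\le2d_T(x,z),\qquad\|g_Tv\|_{g_Tx}\le2d_T(x,z).
\end{equation}

\begin{lemma}\label{le:gibbs}
For $K$ compact and $0<\rho\le1/10$ there is $C$ such that
\[
C^{-1}e^{-hT}\le\mu(B_T(x,\rho))\le Ce^{-hT}\qquad(T\ge0,\ x\in K[T]).
\]
\end{lemma}

\begin{proof}
For fixed $r$, the volume of $Q_T(x,r)$ is $e^{-hT}|V(g_Tx,r)|\,|V(x,r)|$, which is comparable to $e^{-hT}$. The lower bound follows from \eqref{eq:box} and \eqref{eq:chart}. By \eqref{eq:unbox}, if $z\in B_T(x,\rho)$ and $1\le\lambda\le11/10$, then $\lambda z$ has a lift in $x+Q_T(x,1/2)$. This gives the upper bound.
\end{proof}

\subsection{Recurrence}

Two more known estimates will be used. The first is due to Eskin and Masur \cite{EMa} and Athreya \cite{Ath}; we use the horocycle form given by Avila and Gou\"ezel \cite[\S6]{AG}. For $0<\delta<1/4$ put $W=e^{(1+\delta)\ell}$. There is $C=C(\delta)$ such that
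\begin{equation}\label{eq:rec}
\int_0^1W(g_tu_sx)\,ds\le Ce^{-(1-2\delta)t}W(x)+C\qquad(x\in X,\ t\ge0).
\end{equation}
The second follows from the Siegel--Veech formula \cite{Ve,EMa}:
\begin{equation}\label{eq:tail}
\mu\{\ell\ge R\}\le Ce^{-2R}.
\end{equation}
In particular $W\in L^1(\mu)$.

\section{Large deviations for empirical measures}\label{sec:emp}

This section contains the proof of Theorem~\ref{thm:A}. For $\nu\in\cP$ define the local rate
\[
\bar I(\nu)=-\inf_{\cU\ni\nu}\ \limsup_{T\to\infty}\frac1T\log\mu\{\cE_T\in\cU\},
\]
where $\cU$ is open. This function is lower semicontinuous by its definition. We shall see that it equals $I$.

\subsection{The upper bound}

Fix $0<\delta<1/4$ and $0<r\le10^{-3}$, and let $N\ge1$ be an integer. For a function $F\ge0$ on $X$ put
\[
F^{[\rho]}(x)=\sup\{F(z):z\in B_N(x,\rho)\}.
\]
The symbol $\Av$ denotes an average with respect to Lebesgue measure on $V$.

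\subsubsection{Averaging along unstable leaves}

The following lemma takes the place of the Markov property. The constant lost at each step does not depend on $N$.

\begin{lemma}\label{le:iterate}
Let $F\ge1$ be a bounded Borel function. Suppose that for all $y\in\tilde Y$
\begin{equation}\label{eq:drift}
\Av_{a\in V(y,2r)}F^{[3r]}(y+a)\,W(g_N(y+a))\le\lambda W(y).
\end{equation}
Then $P_n=\prod_{k=0}^{n-1}F\circ g_{kN}$ satisfies $\int P_n\,d\mu\le C(8^h\lambda)^n$ for all $n\ge0$.
\end{lemma}

\begin{proof}
Put $L_n(y)=\Av_{a\in V(y,r)}P_n(y+a)$. For $a\in V(y,r)$, consider the vectors $a'\in V$ with
\[
\|e^N(a'-a)\|_{g_N(y+a)}<r/2.
\]
They form a set of volume $e^{-hN}|V(g_N(y+a),r/2)|$. By \eqref{eq:mono} and Lemma~\ref{le:chart}, each of them satisfies
\begin{gather*}
a'\in V(y,2r),\qquad F(y+a)\le F^{[3r]}(y+a'),\\
e^N(a-a')\in V(g_N(y+a'),r),\\
|V(g_N(y+a'),r)|\le4^h|V(g_N(y+a),r/2)|.
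\end{gather*}
Write $P_{n+1}=F\cdot P_n\circ g_N$, insert the average over $a'$, and exchange the order of integration. We obtain
\[
\int_{V(y,r)}P_{n+1}(y+a)\,da\le4^h\int_{V(y,2r)}F^{[3r]}(y+a')\,L_n(g_N(y+a'))\,da'.
\]
Since $L_0=1\le W$ and $|V(y,2r)|=2^h|V(y,r)|$, induction gives $L_n\le(8^h\lambda)^nW$.

The function $L_n$ descends to $X$. Integrate it over the points $y\in Y$ with area in $[1/2,2]$, and substitute $z=y+a$. The domain of integration contains all pairs $(z,a)$ with $\area(z)\in[1,3/2]$ and $a\in V(z,r/2)$. For these pairs $|V(y,r)|\le4^h|V(z,r/2)|$. Hence $\int P_n\,d\mu\le C\int L_n\,d\mu$, and the integrability of $W$ finishes the proof.
\end{proof}

\subsubsection{Separating the compact part from infinity}

\begin{proposition}\label{pr:test}
There is $C_0=C_0(\delta,r)$, and for every relatively compact $K$ there is $c_K=c(K,\delta,r)>0$, such that the following holds for all $N$. Let $G\ge0$ be bounded and lower semicontinuous, with $G=0$ outside $K[N]$ and $\int G^{[20r]}d\mu\le c_K$. Then for every $\nu\in\cP$
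\[
\bar I(\nu)\ge(1-2\delta)\big(1-\nu(X)\big)+\frac1N\Big(\int\log(1+G)\,d\nu-C_0\Big).
\]
\end{proposition}

\begin{proof}
We have $u_s(y+a)=y+a+s\Im y$. Also $V(y,2r)\subset V(y,3r)+s\Im y$ for $0\le s\le r$. Averaging over $s$ and using \eqref{eq:rec}, we find $C_1=C_1(\delta,r)$ such that
\begin{equation}\label{eq:leafrec}
\Av_{a\in V(y,2r)}W(g_N(y+a))\le C_1\big(e^{-(1-2\delta)N}W(y)+1\big).
\end{equation}
We check \eqref{eq:drift} for
\[
F=1+e^{(1-2\delta)N}\mathbf 1_{\{W>2e^N\}}+G,
\]
one term at a time. We may assume that $y$ has area one.

By \eqref{eq:leafrec}, the first term contributes at most $2C_1W(y)$.

The second term contributes only if $y$ is within $11r$ of $\{W>2e^N\}$. In that case $W(y)\ge e^N$, and \eqref{eq:leafrec} again bounds the contribution by $2C_1W(y)$.

For the third term, $G^{[3r]}(y+a)\ne0$ forces $y$ and $g_N(y+a)$ to lie in $K^+$, where $W$ is bounded. For $b\in V(y,r)$ we have $d_N(y+a,y+a+ib)\le8r$, so
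\[
G^{[3r]}(y+a)\le G^{[20r]}(y+a+ib).
\]
Average over $b$ and apply \eqref{eq:chart}. The contribution is at most $C(K,\delta,r)\int G^{[20r]}d\mu$, which is at most $1$ if $c_K$ is small.

Thus \eqref{eq:drift} holds with $\lambda=4C_1+1$. Put $C_0=\log(8^h\lambda)$ and $n=\lceil T/N\rceil$. By Jensen's inequality, the invariance of $\mu$ and Lemma~\ref{le:iterate},
\[
\int\exp\Big(\frac1NS_T\log F\Big)d\mu\le\frac1N\int_0^N\!\!\int P_n\circ g_s\,d\mu\,ds\le Ce^{C_0T/N}.
\]
The function $\log F$ is lower semicontinuous, and outside a compact set it equals a constant $f_\infty\ge(1-2\delta)N$. Hence
\[
\Psi(\nu)=\nu(\log F)+(1-\nu(X))f_\infty
\]
is lower semicontinuous on $\cP$. Apply Chebyshev's inequality to the open sets $\{\Psi>\Psi(\nu)-\eta\}$ and let $\eta\to0$. This gives $\bar I(\nu)\ge(\Psi(\nu)-C_0)/N$, which implies the statement.
\end{proof}

\subsubsection{Choosing the test function}

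We first bound the decay of Bowen balls for an arbitrary invariant measure. The partition in the proof is due to Ma\~n\'e \cite{Ma}.

\begin{lemma}\label{le:mane}
If $\nu\in\cI$ and $K$ is open and relatively compact, then
\[
\limsup_{N\to\infty}\frac1N\int_{K[N]}-\log\nu(B_N(x,r))\,d\nu(x)\le h_\nu.
\]
\end{lemma}

\begin{proof}
Choose $\rho<r$ such that distinct lifts of any point of $K$ are more than $2\rho$ apart. Let $K_n\subset K$ be the set where the first return time of $g_1$ to $K$ equals $n$. Then $\sum n\,\nu(K_n)\le1$.

Cut $K_n$ into at most $Ce^{2n\dim X}$ Borel sets of diameter less than $\rho e^{-2n}$. Together with $X\setminus K$, these sets form a partition $\xi$ modulo a $\nu$-null set. Its entropy is finite because the return time is integrable. Put $\xi^N=\bigvee_{k=0}^Ng_{-k}\xi$.

Let $x\in K[N]$ and $z\in\xi^N(x)$. If $x\in K_n$, choose lifts of $x$ and $z$ at distance less than $\rho e^{-2n}$. Their orbits remain $\rho$-close up to time $n$. If $n\le N$, then $g_nx$ and $g_nz$ lie in one piece of some $K_{n'}$. By the choice of $\rho$, the same lifted orbits are then less than $\rho e^{-2n'}$ apart at time $n$. Continuing in this way gives $\xi^N(x)\subset B_N(x,r)$.

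The integral in the statement is therefore at most $H_\nu(\xi^N)$. Finally, $H_\nu(\xi^N)/N$ converges to the entropy of $g_1$ relative to $\xi$, which is at most $h_\nu$.
\end{proof}

\begin{proposition}\label{pr:upper}
We have $\bar I\ge I$ on $\cP$, and $\bar I>0$ on $\cI\setminus\{\mu\}$.
\end{proposition}

\begin{proof}
For $f\in C_c(X)$ we have $|\cE_T(x)(f\circ g_s-f)|\le2|s|\,\|f\|/T$. So $\bar I=\infty$ at every measure that is not invariant.

Consider $m\nu$ with $\nu\in\cI$. Take $K$ open and relatively compact, and set
\[
G(x)=c\,e^{hN}\,\nu(B_N(x,r))\,\mathbf 1_{K[N]}(x).
\]
This function is lower semicontinuous, and
\[
G^{[20r]}(x)\le c\,e^{hN}\,\nu\big(K^+[N]\cap B_N(x,21r)\big).
\]
By Fubini's theorem and Lemma~\ref{le:gibbs}, we have $\int G^{[20r]}d\mu\le c_K$ for some $c>0$ independent of $N$. By Lemma~\ref{le:mane},
\[
\liminf_{N\to\infty}\frac1N\int\log(1+G)\,d\nu\ge\big(1-2\nu(X\setminus K)\big)h-h_\nu.
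\]
Apply Proposition~\ref{pr:test} to $m\nu$. Let $N\to\infty$, then let $K$ exhaust $X$, and then let $\delta\to0$. This gives $\bar I(m\nu)\ge I(m\nu)$.

Now let $\nu\in\cI\setminus\{\mu\}$. Take a bounded uniformly continuous $f$ with $\mu(f)=0$ and $\nu(f)=4\eta>0$. Choose $r$ so small that $f$ varies by less than $\eta$ over distance $20r$, and fix $\delta$. This determines $C_0$.

For every $N$ we have $\nu\{S_Nf>2\eta N\}\ge2c$, where $c=\eta/\|f\|$. Choose an open relatively compact $K$ with $\nu(X\setminus K)<c/2$, and a number $L$ with $c\log(1+L)>C_0$. Let $G$ be $L$ times the indicator function of $K[N]\cap\{S_Nf>2\eta N\}$. Then $\int\log(1+G)\,d\nu>C_0$. On the other hand,
\[
\int G^{[20r]}d\mu\le L\,\mu\{S_Nf>\eta N\}\longrightarrow0
\]
by the ergodic theorem. For large $N$, Proposition~\ref{pr:test} gives $\bar I(\nu)>0$.
\end{proof}

\subsection{The lower bound}

\subsubsection{Gluing orbit segments}

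We need a version of Bowen's specification property for segments with both ends in a compact set. Related shadowing arguments for the Teichm\"uller flow appear in \cite{EMR,Ha0}.

\begin{lemma}\label{le:transition}
Let $K$ be compact and $\eta>0$. There is $\tau\ge1$ with the following property. For all $x,y\in K$ there are $a\in E^u_y\cap V(y,\eta)$ and $b\in V(x,\eta)$ such that $g_\tau(y+a)$ and $x+ib$ determine the same point of $X$.
\end{lemma}

\begin{proof}
Suppose first that $x,y\in\tilde X$ are at a small distance $\rho$. Put
\[
\lambda=\langle\Re x,\Im y\rangle,\qquad a=\lambda^{-1}\Re x-\Re y,\qquad b=\lambda\Im y-\Im x.
\]
By Lemma~\ref{le:chart}, we have $\lambda=1+O(\rho)$, and $a,b$ have norm $O(\rho)$. Moreover $a\in E^u_y$ and $\lambda(y+a)=x+ib$.

By mixing and compactness there is $\tau\ge1$ such that, for all $x,y\in K$, some point $y'$ satisfies $d(y,y')<\rho$ and $d(g_\tau y',x)<\rho$. Choose lifts with the same properties. The first paragraph, applied to $y'$ and $y$, gives a vector $a'\in E^u_y$. By \eqref{eq:mono}, the point $g_\tau(y+a')$ is within $O(\rho)$ of $g_\tau y'$, and hence of $x$.

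Apply the first paragraph again, to $x$ and $g_\tau(y+a')$, and call the resulting vectors $a''$ and $b$. Then $a=a'+e^{-\tau}a''$ lies in $E^u_y$ and has norm $O(\rho)$, by \eqref{eq:mono}. It remains to take $\rho$ small.
\end{proof}

A \emph{segment over $K$} is a pair $(x,n)$ with $n\ge0$ real and $x\in K[n]$. A \emph{word} is a finite sequence $w=((x_1,n_1),\dots,(x_k,n_k))$ of segments. Given $\tau$ and $\rho$, put $t_j=\sum_{i<j}(n_i+\tau)$ and $|w|=t_k+n_k$, and let
\[
Z(w)=\{z\in X:d_{n_j}(g_{t_j}z,x_j)<\rho\text{ for }j=1,\dots,k\}.
\]

\begin{lemma}\label{le:glue}
For $K$ compact and $0<\rho\le1/10$ there are $\tau\ge1$ and $c>0$ such that $\mu(Z(w))\ge ce^{-h|w|}$ for every word $w$ over $K$.
\end{lemma}

\begin{proof}
Let $C,\chi$ be given by Lemma~\ref{le:hyp} for $K'=\bigcup_{|t|\le1}g_tK^+$. Choose $\eta$ with $4\eta(1+C/(1-e^{-\chi}))<\rho/2$. Let $\tau$ be given by Lemma~\ref{le:transition} for $K^+$ and $\eta$. Put $s_j=t_j+n_j$. Starting from $z_1=x_1$, we construct points $z_j\in X$ such that
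\begin{equation}\label{eq:shadow}
d_{n_i}(g_{t_i}z_j,x_i)\le4\eta\Big(1+C\sum_{l=0}^{j-i-1}e^{-\chi l}\Big)<\frac\rho2\qquad(i\le j).
\end{equation}

Suppose that $z_j$ has been found. Then $g_{s_i}z_j\in K^+$ for all $i\le j$. Apply Lemma~\ref{le:transition} to $y=g_{s_j}z_j$ and $x=x_{j+1}$, and put $z_{j+1}=z_j+e^{-s_j}a$. By \eqref{eq:mono},
\[
d_{n_{j+1}}(g_{t_{j+1}}z_{j+1},x_{j+1})\le4\eta.
\]
For $i\le j$, the orbit of $z_j$ spends time at least $j-i$ in $K'$ during $[s_i,s_j]$. Lemmas~\ref{le:hyp} and~\ref{le:chart} then give
\[
d_{n_i}(g_{t_i}z_{j+1},g_{t_i}z_j)\le4\eta\,Ce^{-\chi(j-i)}.
\]
This proves \eqref{eq:shadow} for $j+1$.

Finally, $Z(w)$ contains $B_{|w|}(z_k,\rho/2)$, and $z_k\in K^+[\,|w|\,]$. Lemma~\ref{le:gibbs} gives the result.
\end{proof}

\subsubsection{Long excursions}

An orbit stays far away for as long as one saddle connection stays short. The next lemma gives the cost of this event and shows that the orbit can then return quickly.

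\begin{lemma}\label{le:excursion}
For $1/2<\theta<1$ there are a compact set $K$ and a constant $C$ with the following property. If $R\ge C$ and $2R\le\theta n$, then there is a Borel set $A\subset K[n]$ such that $\mu(A)\ge C^{-1}e^{-2R}$ and
\[
\ell(g_tx)\ge R-|t-R|-C\qquad(x\in A,\ t\ge0).
\]
\end{lemma}

\begin{proof}
Rotate any surface of $X$ so that a saddle connection $\gamma$ becomes vertical. Nearby, $\gamma$ persists, and the surfaces on which it is vertical form a hypersurface transverse to the horocycle flow. Let $H$ be a small closed ball in this hypersurface. In the flow box $(y,s)\mapsto u_sy$, with $y\in H$ and $0\le s\le s_0$, the measure $\mu$ is the product of a nonzero measure on $H$ with $ds$.

Let $0\le s\le e^{-2R}\le s_0$. The length of $\gamma$ on $g_tu_sy$ is at most $C(e^{t-2R}+e^{-t})$. This gives the inequality for $\ell$.

Take $\delta=(1-\theta)/2$. We have
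\begin{gather*}
g_nu_sy=g_{n-R}\,u_{se^{2R}}\,g_Ry,\qquad W(g_Ry)\le Ce^{(1+\delta)R},\\
(1-2\delta)(n-R)\ge(2-\theta)R\ge(1+\delta)R.
\end{gather*}
By \eqref{eq:rec}, the average of $W(g_nu_sy)$ over $s\in[0,e^{-2R}]$ is bounded by a constant $C'$. So for each $y$, at least half of these $s$ satisfy $W(g_nu_sy)\le2C'$. Let $A$ consist of the corresponding points $u_sy$, and let $K$ contain the flow box and $\{W\le2C'\}$.
\end{proof}

\subsubsection{Separated sets}

Call $\nu\in\cP$ \emph{elementary} if it is an ergodic element of $\cI$ or the zero measure. In the first case $h-I(\nu)=h_\nu$, and in the second $h-I(\nu)=h-1$.

\begin{lemma}\label{le:separated}
Let $\nu$ be elementary, let $\cU$ be a neighbourhood of $\nu$, and let $\beta<h-I(\nu)$. There are a compact set $K$ and $\rho>0$ such that, for every large integer $n$, the set $K[n]\cap\{\cE_n\in\cU\}$ contains at least $e^{\beta n}$ points at mutual $d_n$-distance at least $2\rho$.
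\end{lemma}

\begin{proof}
Suppose that $\nu=0$. Apply Lemma~\ref{le:excursion} with $R=\theta n/2$. For $x\in A$, the measure $\cE_n(x)$ gives mass at most $1-\theta+O(1/n)$ to any fixed compact set. It therefore lies in $\cU$ if $\theta$ is close to $1$ and $n$ is large. Since $\mu(A)\ge C^{-1}e^{-n}$, Lemma~\ref{le:gibbs} shows that a maximal $(1/10)$-separated subset of $A$ for $d_n$ has at least $ce^{(h-1)n}$ points.

Suppose that $\nu$ is ergodic. Choose an ergodic component $\nu'$ of $\nu$ for $g_1$ whose entropy exceeds $\beta$ and such that $\cE_T(x)\to\nu$ for $\nu'$-almost every $x$. If $K$ and $n$ are large, then $K[n]\cap\{\cE_n\in\cU\}$ has $\nu'$-measure at least $1/2$.

Regard $g_1$ as a homeomorphism of the one-point compactification, equipped with any metric. By Katok's entropy formula \cite[Theorem 1.1]{Ka}, there is $\rho'>0$ such that, for large $n$, every set of $\nu'$-measure at least $1/2$ contains at least $e^{\beta n}$ points that are $(n,\rho')$-separated in that metric. The inclusion of $(X,d)$ in the compactification is uniformly continuous. So these points are $2\rho$-separated for $d_n$, with $\rho$ independent of $n$.
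\end{proof}

We may decrease $\rho$ freely. The balls $B_n(x,\rho)$ around the separated points are disjoint, so Lemma~\ref{le:gibbs} gives $\beta\le h$. Hence $h_\nu\le h$ for ergodic $\nu$, and then for all $\nu\in\cI$ by ergodic decomposition.

\subsubsection{The general invariant measure}

\begin{proposition}\label{pr:lower}
Let $\nu\in\cP$ be invariant, let $\cU\ni\nu$ be open, and let $K_0$ be compact with nonempty interior. Then
\[
\liminf_{T\to\infty}\frac1T\log\mu\big(K_0[T]\cap\{\cE_T\in\cU\}\big)\ge-I(\nu).
\]
\end{proposition}

\begin{proof}
By ergodic decomposition, $\nu$ is an average of elementary measures, and $I(\nu)$ is the same average of their rates. These rates lie in $[0,h]$. We can therefore approximate $\nu$ and $I(\nu)$ simultaneously by finite averages. So we may assume that $\nu=\sum_{i=1}^q\alpha_i\nu_i$, with $\nu_i$ elementary, $\alpha_i>0$ and $\sum\alpha_i=1$.

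Choose finitely many functions $f\in C_c(X)$, and $\eta>0$, such that the inequalities $|\nu'(f)-\nu(f)|<3\eta$ imply $\nu'\in\cU$. Fix $\beta_i<h-I(\nu_i)$. Apply Lemma~\ref{le:separated} to $\nu_i$, to $\beta_i$, and to the neighbourhood defined by $|\nu'(f)-\nu_i(f)|<\eta$. This gives separated sets $E_i(n)$, and we may use the same $K$ and $\rho\le1/10$ for all $i$.

Fix an interior point $x_*$ of $K_0$. Enlarge $K$ so that it contains $g_{-s}x_*$ for $0\le s\le q$. Decrease $\rho$ so that $K_0$ contains the $\rho$-ball about $x_*$ and each $f$ varies by less than $\eta$ over distance $\rho$. Let $\tau$ be given by Lemma~\ref{le:glue}, and put $n_i=\lfloor\alpha_i(T-(q+1)\tau)\rfloor$. Consider the words
\[
w=\big((x_*,0),(x_1,n_1),\dots,(x_q,n_q),(g_{-s}x_*,s)\big),\qquad x_i\in E_i(n_i),
\]
where $s\in[0,q]$ is chosen so that $|w|=T$.

The sets $Z(w)$ are pairwise disjoint. For large $T$ they are contained in $K_0[T]\cap\{\cE_T\in\cU\}$. Their total measure is at least $c\exp(\sum\beta_in_i-hT)$. Let $T\to\infty$, and then let $\beta_i\to h-I(\nu_i)$.
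\end{proof}

\subsection{The rate function}

Proposition~\ref{pr:lower} gives the lower bound of Theorem~\ref{thm:A}. A closed subset of $\cP$ is compact, so the upper bound follows from $\bar I\ge I$ by taking a finite cover.

Proposition~\ref{pr:lower} also gives $\bar I\le I$. Thus $I=\bar I$ is lower semicontinuous. We have $I(m\nu)\ge1-m$ because $h_\nu\le h$, and $I>0$ on $\cI\setminus\{\mu\}$ by Proposition~\ref{pr:upper}. The upper bound for $\cF=\cP$ shows that $I$ has a zero, which must then be $\mu$. Theorem~\ref{thm:A} is proved.

\section{Large deviations for Birkhoff integrals}\label{sec:birk}

To obtain Theorems~\ref{thm:B} and~\ref{thm:C}, we turn sets of returning orbit segments into invariant probabilities. The segments are allowed to have different lengths, which will matter in Section~\ref{sec:holder}.

\subsection{From orbit segments to invariant measures}

\begin{proposition}\label{pr:closing}
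For $K$ compact and $0<\rho\le1/20$ there is $C$ with the following property. Let $A$ be a Borel set of positive measure. Let $n:A\to[1,\infty)$ take finitely many values and satisfy $x\in K[n(x)]$ for all $x\in A$. For bounded continuous $f$ put
\[
\underline S(f)=\inf\{S_{n(x)}f(z):x\in A,\ z\in B_{n(x)}(x,\rho)\}.
\]
Then there are a compactly supported $\nu\in\cI$ and $\bar n\in[\min n,\max n+C]$ such that, for all such $f$,
\[
h-h_\nu\le\frac{C-\log\mu(A)}{\bar n},\qquad
\nu(f)\ge\frac{\underline S(f)-C\|f\|}{\bar n}.
\]
\end{proposition}

\begin{proof}
Select points $x_i\in A$ one after another, and put $n_i=n(x_i)$. At each step take a point with the least value of $n$ among those not yet covered by the balls $B_{n_i}(x_i,2\rho)$. The process stops, by compactness. The balls then cover $A$, and
\[
d_{\min(n_i,n_j)}(x_i,x_j)\ge2\rho\qquad(i\ne j).
\]
By Lemma~\ref{le:gibbs}, the sum $\Sigma=\sum e^{-hn_i}$ is at least $c\mu(A)$. Choose a rational probability vector $p$ so close to $(e^{-hn_i}/\Sigma)_i$ that
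\[
H(p):=-\sum p_i\log p_i\ge h\sum p_in_i+\log\Sigma-1.
\]
Let $\tau$ be given by Lemma~\ref{le:glue}, and put $\bar n=\tau+\sum p_in_i$.

Let $k$ be such that all $kp_i$ are integers. Consider the words in which each $(x_i,n_i)$ occurs exactly $kp_i$ times. There are $e^{kH(p)-o(k)}$ of them, and each has $|w|=k\bar n-\tau$. The sets $Z(w)$ are disjoint, because the first segments at which two words differ start at the same time. Their union therefore has measure at least $e^{k(H(p)-h\bar n)-o(k)}$.

For $z\in Z(w)$, the measure $\cE_{k\bar n}(z)$ is supported in a compact set $K'$ independent of $k$. It gives each $f$ an integral at least $(\underline S(f)-\tau\|f\|)/\bar n$. The probabilities on $K'$ that satisfy all these inequalities form a closed subset of $\cP$. By Theorem~\ref{thm:A}, this subset contains a measure $\nu$, necessarily invariant, with
\[
h-h_\nu=I(\nu)\le h-\frac{H(p)}{\bar n}\le\frac{h\tau+1-\log\Sigma}{\bar n}.\qedhere
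\]
\end{proof}

\subsection{The entropy at infinity}

The inequality in Theorem~\ref{thm:B} is the lower semicontinuity of $I$.

For the equality, fix $\eta>0$, finitely many functions $f\in C_c(X)$, and a compact set $K$ with nonempty interior. Choose $\rho$ so that each $f$ varies by less than $\eta$ over distance $\rho$. Let $A$ be the set of $x\in K[T]$ with $|\cE_T(x)(f)-m\nu(f)|<\eta$ for each $f$. Its measure is bounded below by Proposition~\ref{pr:lower}.

Apply Proposition~\ref{pr:closing} with $n\equiv T$ to the functions $\pm f$. For large $T$ we obtain a compactly supported $\nu'\in\cI$ with
\[
|\nu'(f)-m\nu(f)|<3\eta,\qquad h-h_{\nu'}\le I(m\nu)+\eta.
\]
Since $\eta$ and the functions $f$ are arbitrary, Theorem~\ref{thm:B} follows.

\subsection{The rates}

We now prove Theorem~\ref{thm:C}. Put $M=\|\vfi\|$. Let $\hat\vfi$ be bounded and upper semicontinuous on $X\cup\{\infty\}$, with $\hat\vfi\ge\vfi$ on $X$. The probabilities on the compactification that give $\hat\vfi$ an integral at least $\epsilon$ form a closed set. So Theorem~\ref{thm:A} gives
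\begin{multline}\label{eq:contract}
\limsup_{T\to\infty}\frac1T\log\mu\big(D_T(\vfi,\epsilon)\big)\\
\le-\inf\big\{I(m\nu):m\nu(\hat\vfi)+(1-m)\hat\vfi(\infty)\ge\epsilon\big\},
\end{multline}
where $\nu\in\cI$ and $0\le m\le1$. The infimum is attained if it is finite.

For item (1), let $\hat\vfi$ be the upper semicontinuous envelope of $\vfi$, with $\hat\vfi(\infty)=M$. Then $\mu(\hat\vfi)=0$, so the constraint excludes $\mu$ and the infimum is positive. The same argument applies to $-\vfi$.

From now on $\vfi$ is continuous and $\epsilon\ne\epsilon_\vfi$. The set
\[
\{\nu\in\cP:\nu(\vfi)-(1-\nu(X))M>\epsilon\}
\]
is open and contains every $\nu\in\cI$ with $\nu(\vfi)>\epsilon$. Proposition~\ref{pr:lower} and the continuity of $J_\vfi$ at $\epsilon$ give the lower bounds in items (2) and (3). The upper bounds remain.

\subsubsection{Observables with a limit at infinity}

Let $\hat\vfi$ be the continuous extension of $\vfi$, and let $m\nu$ satisfy the constraint in \eqref{eq:contract}. Theorem~\ref{thm:B} gives $\nu_k\in\cI$ with $\lim\nu_k(\vfi)\ge\epsilon$ and $h-h_{\nu_k}\to I(m\nu)$. By continuity, $I(m\nu)\ge J_\vfi(\epsilon)$.

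\subsubsection{Small slopes}

Let $\hat\vfi=\vfi$ on $X$ and $\hat\vfi(\infty)=M$. Let $s\in[0,1/M]$ be the left derivative of $J_\vfi$ at $\epsilon$. By convexity, the affine function $L(t)=J_\vfi(\epsilon)+s(t-\epsilon)$ lies below $J_\vfi$. Thus $h-h_\nu\ge L(\nu(\vfi))$ for all $\nu\in\cI$. Also $L(0)\le0$, so $L(M)\le1$. Under the constraint in \eqref{eq:contract} we obtain
\[
I(m\nu)\ge mL(\nu(\vfi))+(1-m)L(M)\ge L(\epsilon)=J_\vfi(\epsilon).
\]
This completes item (2).

\subsubsection{Orbits with both ends in a compact set}

Let $\vfi$ be uniformly continuous and let $\eta>0$. Choose $\rho$ so that $\vfi$ varies by less than $\eta$ over distance $\rho$. Put $A=D_T(\vfi,\epsilon)\cap K[T]$.

If $\mu(A)>0$, apply Proposition~\ref{pr:closing} with $n\equiv T$. We have $\underline S(\vfi)\ge(\epsilon-\eta)T$, so $\nu(\vfi)\ge\epsilon-2\eta$ for large $T$. Therefore
\[
\frac1T\log\mu(A)\le\frac CT-J_\vfi(\epsilon-2\eta).
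\]
Letting $T\to\infty$ and then $\eta\to0$ gives item (3). Theorem~\ref{thm:C} is proved.

\section{Application to H\"older observables}\label{sec:holder}

\subsection{Small deviations}

Let $\vfi$ satisfy the hypotheses of Theorem~\ref{thm:D}(1), and put $M=\|\vfi\|$. We shall use the periodic orbit to verify the slope condition of Theorem~\ref{thm:C}(2) for $\vfi$ or for $-\vfi$.

\subsubsection{Bounded distortion}

Nearby orbits need not approach each other in the thin part, so we restrict the segments under consideration. Say that $x\in K$ is \emph{forward $(K,L)$-regular} if, for every $T\ge0$, its orbit spends time at least $T/2-L$ in $K$ during $[0,T]$. \emph{Backward} regularity is defined in the same way with $[-T,0]$. If $\mu(K)>1/2$, then almost every point of $K$ has both properties for some $L$.

\begin{lemma}\label{le:distortion}
Given $K$ compact and $L$, there is $C$ with the following property. If $x$ is forward $(K,L)$-regular, $g_nx$ is backward $(K,L)$-regular and $z\in B_n(x,1/100)$, then $|S_n\vfi(z)-S_n\vfi(x)|\le C$.
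\end{lemma}

\begin{proof}
Write $z=x+a+ib$ as in \eqref{eq:unbox}. Put $\alpha=\langle a,\Im x\rangle$ and $\beta=\langle\Re x,b\rangle$. By Lemma~\ref{le:chart}(2), both have absolute value at most $1/50$. The vectors
\[
a_0=a-\alpha\Re x\in E^u_x,\qquad b_0=b-\beta\Im x\in E^s_x
\]
satisfy $\|e^na_0\|_{g_nx}\le1/25$ and $\|b_0\|_x\le1/25$. The point $x+\alpha\Re x+i\beta\Im x$ is a multiple of $g_sx$ for some $|s|\le1$. Lemmas~\ref{le:chart} and~\ref{le:hyp} now give
\[
d(g_tz,g_{t+s}x)\le C\big(e^{-\chi t/2}+e^{-\chi(n-t)/2}\big)\qquad(0\le t\le n).
\]
Since $\vfi$ is bounded and H\"older, the lemma follows by integration.
\end{proof}

\subsubsection{Using the periodic orbit}

\begin{lemma}\label{le:slope}
There is $\nu\in\cI$ with $h-h_\nu<|\nu(\vfi)|/M$.
\end{lemma}

\begin{proof}
Let $p$ have period $\omega$, with $\Delta=|S_\omega\vfi(p)|>0$. Take a compact set $K$ with $\mu(K)>1/2$ that contains the $1$-neighbourhood of the orbit of $p$. Choose $\rho\le1/16$ so that $\vfi$ varies by less than $\Delta/(2\omega)$ over distance $8\rho$.

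By Fubini's theorem there are $a_0\in V(p,\rho)$, a number $L$ and a set $E\subset V(p,\rho)$ of positive volume such that $p+a_0+ib$ is backward $(K,L)$-regular for all $b\in E$. By \eqref{eq:mono} and Lemma~\ref{le:chart}, the point $p+a+ib$ is then backward $(K^+,L)$-regular for all $a\in V(p,\rho)$ and $b\in E$. Increase $L$ so that the set $\Lambda$ of forward $(K,L)$-regular points has measure greater than $1/2$.

For an integer $j\ge1$, let $A_j\subset X$ be the set determined by the points
\[
p+a+ib,\qquad\|e^{j\omega}a\|_{g_{j\omega}p}<\rho,\quad b\in E.
\]
It has positive measure, and it lies in $B_{j\omega}(p,8\rho)$ by \eqref{eq:box}. So for $y\in A_j$ we have $|S_{j\omega}\vfi(y)|\ge j\Delta/2$, and both $y$ and $g_{j\omega}y$ are backward $(K^+,L)$-regular.

Almost every $x\in\Lambda$ enters $A_j$ at some integer time $t\ge1$. One of the two times $n=t$ and $n=t+j\omega$ then satisfies $|S_n\vfi(x)|\ge j\Delta/4$. Discard the points for which $t$ is very large, and keep the more frequent sign. We obtain a sign $\pm$, a set $A\subset\Lambda$ with $\mu(A)\ge1/4$, and a function $n$ on $A$ with finitely many values, such that
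\[
\pm S_{n(x)}\vfi(x)\ge j\Delta/4
\]
and $g_{n(x)}x$ is backward $(K^+,L)$-regular for all $x\in A$.

Apply Proposition~\ref{pr:closing} with the compact set $K^+$ and radius $1/100$, and use Lemma~\ref{le:distortion}. This gives $\nu\in\cI$ and $\bar n$ with
\[
h-h_\nu\le\frac C{\bar n},\qquad\pm\nu(\vfi)\ge\frac{j\Delta/4-C}{\bar n},
\]
where $C$ does not depend on $j$. Taking $j$ large proves the lemma.
\end{proof}

\subsubsection{The two-sided rate}

Replacing $\vfi$ by $-\vfi$ if necessary, we may assume that $h-h_\nu<\nu(\vfi)/M$ for some $\nu\in\cI$. Then $\epsilon_\vfi>0$, and by convexity the right derivative of $J_\vfi$ at $0$ is less than $1/M$. So for small $\epsilon>0$, Theorem~\ref{thm:C}(2) applies to $\vfi$, and $J_\vfi(\epsilon)<\epsilon/M$.

If some invariant probability satisfies the same inequality for $-\vfi$, then Theorem~\ref{thm:C}(2) applies to $-\vfi$ as well, for small $\epsilon$.

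Otherwise $h-h_\nu\ge\nu(-\vfi)/M$ for every $\nu\in\cI$. Then $J_{-\vfi}(\epsilon)\ge\epsilon/M$. Moreover \eqref{eq:contract}, with the value $M$ at infinity, gives
\[
\limsup_{T\to\infty}\frac1T\log\mu\big(D_T(-\vfi,\epsilon)\big)\le-\frac\epsilon M<-J_\vfi(\epsilon).
\]

In both cases $\frac1T\log\mu\{|S_T\vfi|\ge\epsilon T\}$ converges to $-\min(J_\vfi(\epsilon),J_{-\vfi}(\epsilon))$. This is Theorem~\ref{thm:D}(1).

\subsection{An observable without a rate}

Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous and piecewise linear, with $\Phi(0)=0$ and with slopes alternately equal to $1$ and $1/2$. Let the intervals of linearity grow so fast that
\begin{equation}\label{eq:osc}
\liminf_{t\to\infty}\frac{\Phi^{-1}(t)}t=1,\qquad\limsup_{t\to\infty}\frac{\Phi^{-1}(t)}t=2.
\end{equation}
Put $f=\Phi\circ\ell$ and $\vfi_0=f\circ g_1-f$. The function $\vfi_0$ is Lipschitz, $\|\vfi_0\|\le1$, and
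\begin{equation}\label{eq:cob}
\big|S_T\vfi_0(x)-f(g_Tx)+f(x)\big|\le1.
\end{equation}
By the ergodic theorem and Poincar\'e recurrence, $\nu(\vfi_0)=0$ for all $\nu\in\cI$.

Fix $0<\epsilon<1/2$. If $|S_T\vfi_0(x)|\ge\epsilon T$, then $f(x)$ or $f(g_Tx)$ is at least $\epsilon T-1$. By \eqref{eq:tail} and the invariance of $\mu$,
\[
\mu\{|S_T\vfi_0|\ge\epsilon T\}\le Ce^{-2\Phi^{-1}(\epsilon T)}.
\]

For the reverse inequality, choose $\theta\in(1/2,1)$ with $\theta/(2-\theta)>2\epsilon$. Put $R=\Phi^{-1}(\epsilon T)+C'$ and $n=T+R$, where $C'$ is a constant. Since $R\le2\epsilon T+C'$, we have $2R\le\theta n$ for large $T$. Let $A$ and $K$ be given by Lemma~\ref{le:excursion}. Every $x\in g_RA$ satisfies $\ell(x)\ge R-C$ and $g_Tx\in K$. If $C'$ is large enough, then \eqref{eq:cob} gives $S_T\vfi_0(x)\le-\epsilon T$. Since $\mu(g_RA)\ge C^{-1}e^{-2R}$, we conclude that
\[
\log\mu\{|S_T\vfi_0|\ge\epsilon T\}=-2\Phi^{-1}(\epsilon T)+O(1).
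\]
Together with \eqref{eq:osc}, this finishes the proof of Theorem~\ref{thm:D}.

\end{document}
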